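\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Renormalized multiple self-intersection local times and the Wiener sausage of fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $k$-fold self-intersection local time of $d$-dimensional fractional Brownian motion can be renormalized in $L^2$ if and only if $Hd<(2k-1)/(2k-2)$, and that the renormalized process is H\"older continuous. We then identify these processes as the coefficients in an asymptotic expansion of the volume of the $\eps$-neighborhood of the path. When $Hd=1$ both results hold to all orders, which extends theorems of Dynkin and Le Gall on planar Brownian motion to every dimension $d\ge2$. For $d\ge3$ the expected volume has an iterated logarithm correction which is absent in the Brownian case.
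\end{abstract}

{\bf Key words:} Intersection local time, Fractional Brownian motion, Renormalization, Wiener sausage.

{\bf AMS Subject classification:} 60G22, 60J55, 60F25

\section{Introduction}

The $k$-fold self-intersection local time of a path $B$ in $\R^d$ is the formal integral
\begin{equation}\label{formal}
\alpha_k(t):=\int_{0<s_1<\dots<s_k<t}\ \prod_{i=1}^{k-1}\delta(B_{s_{i+1}}-B_{s_i})\,ds .
\end{equation}
It is the $k$-body interaction in continuum polymer models, and it appears in path representations of Euclidean field theories. For planar Brownian motion it is infinite. Varadhan \cite{Va} renormalized $\alpha_2$ by subtracting its mean, and Dynkin \cite{Dy} renormalized every $\alpha_k$ by subtracting a combination of $\alpha_1,\dots,\alpha_{k-1}$. Le Gall \cite{LG} then showed that the resulting variables are the coefficients in a complete asymptotic expansion of the area of the Wiener sausage. Rosen \cite{R92,R96} extended these results to planar stable processes. All of this work rests on the Markov property.

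From now on $B$ is a fractional Brownian motion (FBM) in $\R^d$ with Hurst parameter $H$. If $Hd<1$, then $B$ has a continuous local time \cite{Pi} and \eqref{formal} needs no renormalization. If $Hd\ge1$, the known results concern $k=2$. Rosen \cite{R87} treated the plane, and Hu and Nualart \cite{HN} proved that $\alpha_2-\E\alpha_2$ exists in $L^2$ exactly when $Hd<3/2$. Moments and spatial derivatives of $\alpha_2$ are studied in \cite{HNS,JM,DM,DMWY}. Jung and Markowsky \cite[Appendix]{JM} single out the obstacle to importing the Brownian methods: the contributions of disjoint time intervals are dependent, and a substitute is needed for the moment inequality for independent sums. For $k\ge3$ there is a further difficulty, since the terms to be subtracted are random and themselves divergent. To our knowledge, neither a renormalization of $\alpha_k$ for $k\ge 3$ nor a fluctuation theorem for the sausage is known when $Hd\geq 1$ and $H\ne1/2$.

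Here we determine exactly when $\alpha_k$ can be renormalized, and we prove the analogue of Le Gall's expansion. Throughout,
\[
\ka:=Hd-1\ge0,\qquad t\in[0,1].
\]
Let $f$ be a smooth even probability density supported in the unit ball, and let $f_\eps=\eps^{-d}f(\cdot/\eps)$. For an interval $I$ set
\[
L_I(x):=\int_I f_\eps(x-B_s)\,ds,\qquad
\alpha_{k,\eps}(t):=\frac1{k!}\int_{\R^d}L_{[0,t]}(x)^k\,dx .
\]
Given constant-coefficient differential operators $D_1=1,D_2,D_3,\dots$ in $x$, define $\Gamma_k$ and $\gamma_{k,\eps}$ through formal power series in $z$:
\begin{equation}\label{defG}
\exp\Big(\sum_{j\ge1}z^jD_jL_I\Big)=1+\sum_{k\ge1}z^k\Gamma_{k,I},\qquad
\gamma_{k,\eps}(t):=\int_{\R^d}\Gamma_{k,[0,t]}(x)\,dx .
\end{equation}
In particular $\gamma_{1,\eps}(t)=t$. The difference $\alpha_{k,\eps}-\gamma_{k,\eps}$ is a \emph{counterterm of order less than $k$}, by which we mean a functional
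\begin{equation}\label{lower}
\int_{[0,1]^{k-1}}V(s;B_{s_1},\dots,B_{s_{k-1}})\,ds,
\end{equation}
where $V$ is measurable, smooth in space, and bounded together with each of its spatial derivatives.

\begin{theorem}\label{main1}
Let $k\ge2$ and $Hd\ge1$.
\begin{itemize}
\item[(i)] Suppose $Hd<\frac{2k-1}{2k-2}$. There are deterministic operators $D_2,\dots,D_k$, depending on $\eps$ and $f$ but not on $t$, such that $\E\gamma_{j,\eps}(1)=0$ and
\[
\gamma_j(t):=\lim_{\eps\to0}\gamma_{j,\eps}(t)
\]
exists in every $L^p(\Omega)$, $p<\infty$, uniformly in $t$, for $2\le j\le k$. The operator $D_j$ contains only derivatives of even order at most $(j-1)\ka/H$. The limit $\gamma_k$ does not depend on $f$, and it has a modification which is H\"older continuous of any order less than $1-(k-1)\ka$. The variables $1,\gamma_2(1),\dots,\gamma_k(1)$ are linearly independent.
\item[(ii)] Suppose $Hd\ge\frac{2k-1}{2k-2}$. Then $\Var(\alpha_{k,\eps}(1)-C_\eps)\to\infty$ as $\eps\to0$, for every choice of counterterms $C_\eps$ of order less than $k$.
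\end{itemize}
\end{theorem}

For $k=2$ this is the threshold of \cite{HN}. For $d=2$ it agrees with Rosen's sufficient condition \cite{R96} for the stable process of index $1/H$.

The renormalization is explicit when $(k-2)\ka<2H$, which is automatic in (i) if $k=2$, if $Hd=1$, or if $d\le4$. In that case $D_2,\dots,D_{k-1}$ are scalars, and the derivatives in $D_k$ integrate to zero. Writing $a_j=\E\alpha_{j,\eps}(1)$, we get
\begin{equation}\label{invert}
\sum_{j=1}^k z^j\alpha_{j,\eps}(t)=\sum_{j=1}^k\big(z+a_2z^2+a_3z^3+\cdots\big)^j\,\gamma_{j,\eps}(t)\pmod{z^{k+1}} .
\end{equation}
For example, $\gamma_{2,\eps}=\alpha_{2,\eps}-a_2t$ and $\gamma_{3,\eps}=\alpha_{3,\eps}-a_3t-2a_2\gamma_{2,\eps}$. In the remaining cases our counterterms also contain spatial derivatives of self-intersection local times of lower order.

We turn to the sausage. Put $\gamma_1(t)=t$ and
\[
S_\eps(I):=\{x:\dist(x,B(I))\le\eps\},\qquad v(\eps):=\E|S_\eps([0,1])|,
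\]
where $|\cdot|$ denotes Lebesgue measure.

\begin{theorem}\label{main2}
Let $n\ge2$, and suppose that $1\le Hd<\frac{2n-1}{2n-2}$ and $(n-2)\ka<2H$. Then, as $\eps\to0$,
\begin{equation}\label{expansion}
|S_\eps([0,t])|=\sum_{k=1}^n(-1)^{k-1}v(\eps)^k\gamma_k(t)+o\big(v(\eps)^n\big)
\end{equation}
in every $L^p(\Omega)$, $p<\infty$, uniformly in $t$.
\end{theorem}

When $Hd=1$ this holds for every $n$. Taking $n=2$, we see that $v^{-2}(|S_\eps([0,1])|-v)\to-\gamma_2(1)$ throughout the range $1\le Hd<3/2$. The next result gives the size of $v$.

\begin{proposition}\label{mean}
\begin{itemize}
\item[(i)] If $Hd>1$, then $v(\eps)\sim c\,\eps^{d-1/H}$ for some $c\in(0,\infty)$.
\item[(ii)] If $Hd=1$, there is a constant $C_d$ such that
\[
v(\eps)=\frac{(2\pi)^{d/2}}{d\log(1/\eps)-b_d\log\log(1/\eps)+C_d+o(1)},
\]
where
\[
b_d=\int_0^\infty\Big[(1-\rho(s)^2)^{-d/2}-1\Big]\frac{ds}{s},\qquad
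\rho(s)=\frac{(1+s)^{2H}-1-s^{2H}}{2s^H}.
\]
Thus $b_2=0$, while $0<b_d<\infty$ for $d\ge3$.
\end{itemize}
\end{proposition}

The constant $b_d$ shows that the Brownian prescription does not carry over. For planar Brownian motion, a single divergent constant $h=h(\eps)$ makes both $\alpha_{2,\eps}-ht$ and $\alpha_{3,\eps}-2h\alpha_{2,\eps}+h^2t$ converge. At $t=1$ the mean of the second expression is at least $a_3-a_2^2$, which tends to infinity when $Hd=1$ and $d\ge3$; see \eqref{Q}. In physics, David, Duplantier and Guitter \cite{DDG} gave an all-order renormalization of the related Feynman integrals for a Gaussian manifold interacting with a point. We do not use their diagrammatic method.

Our main device is to estimate a random function attached to a time interval against test functions which may depend on the \emph{whole path outside that interval}. Estimates of this kind pass to products over adjacent intervals without any independence. They also pass to sums over many intervals, once finitely many mean moments have been removed. The argument for sums adapts the mixingale decomposition of \cite{Mc} and is close in spirit to stochastic sewing \cite{Le}. The gain of half a power of time from oscillating test functions is familiar from regularization by noise \cite{CG}. The next section proves the two theorems, and the appendix proves Proposition \ref{mean}.

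\section{Proofs}

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $|\cdot|_\infty$ for the spatial supremum norm, and $\ip{F}{G}=\int FG\,dx$. Estimates involving $p$ and $\eta$, whether assumed or proved, are meant for all $p\in[2,\infty)$ and all sufficiently small $\eta>0$. A fixed multiple of $\eta$ will be renamed $\eta$. The constants in $\lesssim$ may depend on $p,\eta,H,d,f$ and on fixed orders and exponents, but never on $\eps$, on time scales, or on intervals. We take $B$ to be indexed by $\R$, with $B_0=0$.

We first recall a consequence of the spectral representation, stated for one coordinate of $B$. If $\omega'\in C_c^\infty(\R)$, there is a variable $W(\omega)$ in the Gaussian space of $B$ with
\begin{equation}\label{CM}
\begin{gathered}
\E[W(\omega)(B_u-B_s)]=\omega(u)-\omega(s),\\
\E W(\omega)^2=\|\omega\|_*^2:=c_H\int|\widehat{\omega'}(\theta)|^2|\theta|^{2H-1}d\theta .
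\end{gathered}
\end{equation}
Note that $\|\omega(\cdot/r)\|_*=r^{-H}\|\omega\|_*$. Taking for $\omega$ a smooth step inside an interval of length $r$, we see that the increment over this interval has conditional variance at least $cr^{2H}$, given all increments to its left and to its right. This gives local nondeterminism in the following form.
\begin{itemize}
\item[(LND)] The increments of $B$ over nonoverlapping intervals of lengths $r_1,\dots,r_q$ have a joint density bounded by $C^q\prod r_i^{-Hd}$. This remains true conditionally on increments over intervals which overlap none of them.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main1}(ii)]
Fix nonzero $\omega_1,\dots,\omega_k\in C_c^\infty(0,1)$ with disjoint supports. For a dyadic interval $J=[s,s+h]\subset[0,1]$ put $\omega_{i,J}(u)=h^H\omega_i((u-s)/h)$. Let $\partial_J$ differentiate a functional twice in each of the $k$ directions $\omega_{i,J}$, acting on the first coordinate of $B$.

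The inner product associated with $\|\cdot\|_*$ is a multiple of $\int\tilde\omega\,(-\Delta)^{H+1/2}\omega$, and $(-\Delta)^{H+1/2}\omega_i(u)=O((1+|u|)^{-2})$. Hence, if $|J'|=h'\le h$,
\[
|(\omega_{i,J},\omega_{i,J'})_*|\lesssim(h'/h)^{1+H}\big(1+\dist(J,J')/h\big)^{-2}.
\]
The Gram matrix of the tensors $\bigotimes_i\omega_{i,J}^{\otimes2}$, indexed by $J$, therefore has bounded row sums. By Stroock's formula \cite{Nu}, the kernel of order $2k$ in the chaos expansion of a smooth functional $F$ is its expected $2k$-th derivative divided by $(2k)!$. Bessel's inequality now gives
\begin{equation}\label{bessel}
\Var F\ge c\sum_J(\E\,\partial_JF)^2 .
\end{equation}

The operator $\partial_J$ annihilates \eqref{lower}, because $k-1$ times cannot meet $k$ disjoint supports. On the other hand,
\begin{multline*}
\E\,\partial_J\alpha_{k,\eps}(1)=\frac{(-1)^k}{(2\pi)^{(k-1)d}}\int_{J^k}\prod_i\omega_{i,J}(s_i)^2\\
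\times\int\prod_i(\xi_i^1)^2\hat f(\eps\xi_i)\,
e^{-\frac12\Var(\sum_i\xi_i\cdot B_{s_i})}\,d\xi_1\cdots d\xi_{k-1}\,ds,
\end{multline*}
where $\xi_k=-\xi_1-\dots-\xi_{k-1}$. The supports are separated, so dominated convergence applies as $\eps\to0$. The limiting integrand is nonnegative and not identically zero. By scaling, the limit is $c_kh^{1-(k-1)\ka}$ with $c_k\ne0$. Thus
\begin{equation}\label{varlow}
\liminf_{\eps\to0}\Var(\alpha_{k,\eps}(1)-C_\eps)\ge c\sum_{j\ge0}2^{j((2k-2)\ka-1)}
\end{equation}
for every $\ka\ge0$. The series diverges when $(2k-2)\ka\ge1$.
\end{proof}

For the rest of this section $\ka<1/2$, so that $H<3/4$. Given a compact interval $J$, let $\HH_J$ be the Gaussian space spanned by the increments of $B$ within $J$. Let $\GG_J$ be the $\sigma$-field generated by the values $B_u$ with $u$ outside the interior of $J$, and let $J^r$ be the closed $r$-neighborhood of $J$.

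The first lemma quantifies the approximate independence of $\HH_J$ from the distant path; compare \cite{NS}. The rate improves when positions are measured from a well chosen center. For Brownian motion this center is the average of the two endpoint values.

\begin{lemma}\label{center}
To each $J=[s,s+h]$ one can assign a random point $Z_J$, covariantly under time shifts and scaling, such that the coordinates of $Z_J-B_s$ lie in $\HH_J$ and the following hold.
\begin{itemize}
\item[(i)] If $J\subset J'$, then $Z_{J'}-Z_J$ is independent of $\HH_J$.
\item[(ii)] Let $r\ge h$, and let $\KK$ be generated by the variables $B_u-Z_J$ with $\dist(u,J)\ge r$. If $F$ is a mean zero function of the increments within $J$, then
\[
\|\E[F\mid\KK]\|_p\lesssim(h/r)^{1-H}\|F\|_p .
\]
If $F$ is also even, the exponent can be taken to be $2-2H$.
\item[(iii)] If $Z_J$ is replaced by $B_s$ in the definition of $\KK$, the displayed bound holds with exponent $\min(H,1-H)$.
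\end{itemize}
\end{lemma}

\begin{proof}
Take $J=[0,1]$ and work with one coordinate. Let $U=\sum c_iB_{t_i}$ with $t_i\in J$ and $\sum c_i=0$. By \eqref{CM}, $|\sum c_i\omega(t_i)|\lesssim\|\omega\|_{C^2(J)}\|U\|_2$ for smooth $\omega$. Since
\[
\E[UB_2]=\tfrac12\sum c_i\big(t_i^{2H}-(2-t_i)^{2H}\big),
\]
the functional $U\mapsto\frac12\sum c_it_i^{2H}$ is bounded on $\HH_J$. Let $Z_J-B_0\in\HH_J$ represent it. Then for every $u$,
\[
\E[U(B_u-Z_J)]=\varphi_U(u):=-\tfrac12\sum c_i|u-t_i|^{2H}.
\]
The right side makes no reference to $J$, which proves (i).

For $\dist(u,J)\ge1/2$, apply the bound above to $\omega(t)=\partial_u^j(|u-t|^{2H}-|u|^{2H})$. It gives $|\varphi_U^{(j)}(u)|\lesssim|u|^{2H-1-j}\|U\|_2$. On $\{\dist(u,J)\ge r\}$ we may thus write $\varphi_U$ as a sum of smooth pieces supported at distances $R\asymp2^ir$, $i\ge0$, each with $\|\cdot\|_*\lesssim R^{H-1}\|U\|_2$. Consequently
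\[
|\E[UV_0]|\lesssim r^{H-1}\|U\|_2\|V_0\|_2
\]
whenever $V_0$ is a combination of values $B_u$ on this set whose coefficients sum to zero.

A general combination of the generators of $\KK$ has the form $V=V_0+\lambda(B_{1+r}-Z_J)$. Pairing it with $W(\omega)$, where $\omega$ is a bump supported in $J^r$ and equal to $1$ on $J$, gives $|\lambda|\lesssim r^{-H}\|V\|_2$. It follows that $\|V_0\|_2\lesssim\|V\|_2$, and then that $|\E[UV]|\le\varrho\|U\|_2\|V\|_2$ with $\varrho=Cr^{H-1}$. Replacing $Z_J$ by $B_0$ adds $Cr^{-H}$ to $\varrho$.

Conditional expectation on $\KK$ maps the $j$-th chaos over $\HH_J$ into the $j$-th chaos, with norm at most $\varrho^j$. On that chaos $\|\cdot\|_p\le(p-1)^{j/2}\|\cdot\|_2$. Both facts are in \cite[Ch.~4, 5]{Ja}. If $\varrho\sqrt{p-1}\le1/2$, we sum over $j\ge1$, or over $j\ge2$ when $F$ is even. Otherwise the claims are trivial.
\end{proof}

The next lemma replaces the moment inequality for independent sums.

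\begin{lemma}\label{mix}
Divide a dyadic interval $I\subset[0,1]$ into $N$ dyadic intervals $J$ of length $h$. Let $X_J$ be measurable with respect to $\GG_I\vee\sigma(B_u:u\in J)$. Suppose that $\|X_J\|_p\le e_0$, and that $\|\E[X_J\mid\GG_{J^{mh}}]\|_p\le e_m$ whenever $m\geq 1$ and $J^{mh}\subset I$. Then
\[
\Big\|\sum_JX_J\Big\|_p\lesssim\sqrt N\Big(e_0+\sum_{m=1,2,4,\dots,N}\sqrt m\,e_m\Big).
\]
\end{lemma}

\begin{proof}
Write $I=[s,t]$, number the intervals from left to right, and let $\E_j$ be conditional expectation on $\GG_{[s+jh,t]}$. These $\sigma$-fields increase with $j$, and $X_j$ is adapted to them. Apart from $j=1$ and $j=N$, the indices fall into the groups $(n,2n]$ and $(N-2n,N-n]$ with $n=1,2,4,\dots,N/4$. In such a group $J^{nh}\subset I$, and we write
\[
X_j=(X_j-\E_{j-2}X_j)+\sum_{m=1,2,4,\dots,n/2}(\E_{j-1-m}-\E_{j-1-2m})X_j+\E_{j-1-n}X_j .
\]
The terms with a given $m$ have norm at most $2e_m$, and they are martingale differences along each residue class of $j$ modulo $m$. By Burkholder's inequality their sum over the group has norm $\lesssim\sqrt{nm}\,e_m$. Likewise the first terms contribute $\lesssim\sqrt n\,e_0$. The last terms contribute at most $ne_n$. Now sum over $n$.
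\end{proof}

We also need to know that few time intervals visit any one place. For dyadic $\sigma\le1$, let $\NN_\sigma$ be the maximum over $x$ of the number of dyadic $J\subset[0,1]$ of length $\sigma$ with $\dist(x,B(J))\le2\sigma^{H-\eta}$. Then
\begin{equation}\label{overlap}
\|\NN_\sigma\|_p\lesssim\sigma^{-2d\eta}.
\end{equation}
Indeed, outside an event of probability $O(\sigma^{-1}e^{-c\sigma^{-2\eta}})$, the oscillation of $B$ on every $J$ is at most $\sigma^{H-\eta}$. There $\binom{\NN_\sigma}{q}$ is bounded by the number of $u_1<\dots<u_q$ in $\sigma\mathbb Z\cap[0,1]$ with all $|B_{u_{i+1}}-B_{u_i}|\le6\sigma^{H-\eta}$. By (LND) and $Hd\ge1$, this number has mean $\lesssim\sigma^{-1}(\sigma^{-d\eta}\log(2/\sigma))^{q-1}$. Taking $q$ large gives \eqref{overlap}.

\medskip
We now define the objects to be estimated. Fix a small dyadic number $\tau$. A \emph{scale} is a number $2^{-j}\in[\tau,1]$, and a \emph{grid interval} is a subinterval of $[0,1]$ with endpoints in $\tau\mathbb Z$. A \emph{local field} $\Phi$ assigns to each grid interval $I=[s,t]$ a random function
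\[
\Phi_I(x)=F_{t-s}\big((B_{s+u}-B_s)_{0\le u\le t-s},\ x-B_s\big),
\]
where $F_{t-s}$ is bounded, measurable, and unchanged when both arguments change sign. We also require that $\Phi_I(x)=0$ when $\dist(x,B(I))>\tau^H$. Whenever $L$ or $\Gamma_k$ appears with $\tau$, the mollification parameter lies in $[\tau^H/4,\tau^H]$. Then $\partial^\beta L$ is a local field for $|\beta|$ even, and
\begin{equation}\label{Lsup}
|\partial^\beta L_J|_\infty\lesssim\tau^{-\ka-H|\beta|}\qquad\text{if }|J|\le\tau.
\end{equation}

The \emph{moments} of $\Phi_I$ are
\[
M_\beta(\Phi_I):=\int\Phi_I(x)(x-Z_I)^\beta dx .
\]
They are functions of the increments within $I$, with the parity of $|\beta|$. We call $\Phi_I$ \emph{neutral} if $\E M_\beta(\Phi_I)=0$ whenever $H|\beta|<1/2$.

A \emph{test for $I$} is a $\GG_I$-measurable random function $\Psi$ with $|\Psi|_\infty\le1$. It is a \emph{$\sigma$-test} if its spectrum, that is, the support of its Fourier transform, lies in $\{|\xi|\ge\sigma^{-H}\}$. Every test is an $\infty$-test, and a test for $I$ is a test for each subinterval of $I$.

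\begin{lemma}\label{sums}
Let $A$ be a local field and $h$ a scale. Suppose $\|\ip{A_J}{\Psi}\|_p\lesssim\mu$ for all dyadic $J$ of length $h$ and all tests for $J$. Then
\[
\|M_\beta(A_J)\|_p\lesssim\mu h^{H|\beta|}.
\]
Moreover, let $I$ be dyadic of length $\ell\ge h$, let $\Psi$ be a $\sigma$-test for $I$, and put $X_J=\ip{A_J}{\Psi}$ for $J\subset I$.
\begin{itemize}
\item[(i)] $\|\sum_JX_J\|_p\lesssim(\ell/h)^{1/2}\big(\max_J\|X_J\|_p+\mu\sigma/h\big)$.
\item[(ii)] If the $A_J$ are neutral and $\sigma\ge h$, then $\|\sum_JX_J\|_p\lesssim(\ell/h)^{1/2}\big((\sigma\wedge\ell)/h\big)^\eta\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Rescale time and space so that $h=1$. The tests $e^{-i\xi\cdot x}$ show that $\|\hat A_J(\xi)\|_p\lesssim\mu$. The Sobolev norm of $A_J$ of order $-d$ is therefore $\lesssim\mu$ in $L^p(\Omega)$. Also $A_J$ is supported in the ball about $Z_J$ of radius $R=2+\sup_{u\in J}|B_u-Z_J|$, which has all moments. Inserting a cutoff, we obtain a variable $Y$ with $\|Y\|_p\lesssim\mu$ such that, simultaneously for all smooth $\psi$,
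\begin{equation}\label{pathwise}
|\ip{A_J}{\psi}|\le Y\max_{|\beta|\le d}\ \sup_{|x-Z_J|\le2R}|\partial^\beta\psi(x)| .
\end{equation}
This gives the bound on the moments.

Let $r\ge1$ with $J^r\subset I$, and take a bump $\omega$ supported in $J^r$, equal to $1$ on $J$, with $\|\omega\|_*=Cr^{-H}$. By \eqref{CM}, $B=\zeta\omega+B^\perp$, where $\zeta$ is a centered Gaussian vector with covariance $cr^{2H}\mathrm{Id}$, independent of $B^\perp$. The $\sigma$-field $\GG_{J^r}$ and the increments within $J$ depend only on $B^\perp$, while $\zeta$ translates $A_J$. Hence
\[
\E[X_J\mid B^\perp]=\ip{A_J}{\bar\Psi(\cdot-\zeta)},
\]
where $\bar\Psi$ is the convolution of $\Psi$ with the law of $\zeta$. The gap in the spectrum of $\Psi$ gives $|\partial^\beta\bar\Psi|_\infty\lesssim(\sigma/r)^K$ for every $K$ and $\beta$. By \eqref{pathwise},
\begin{equation}\label{high}
\|\E[X_J\mid\GG_{J^r}]\|_p\lesssim\mu(\sigma/r)^K .
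\end{equation}
Taking $K=1$, Lemma \ref{mix} gives (i).

Now let $A_J$ be neutral. We claim that for every test $\Psi$ for $I$,
\begin{equation}\label{low}
\|\E[\ip{A_J}{\Psi}\mid\GG_{J^r}]\|_p\lesssim\mu\,r^{-1/2+\eta}.
\end{equation}
Put $\lambda=r^{1-\eta}$. A smooth frequency cutoff splits $\Psi$ into a bounded multiple of a $\lambda$-test and a function $\Psi_1$ with $|\partial^\beta\Psi_1|_\infty\lesssim\lambda^{-H|\beta|}$. The first part is handled by \eqref{high} with $K$ large. For the second, Taylor's formula at $Z_J$ and \eqref{pathwise} give, in $L^p$,
\[
\ip{A_J}{\Psi_1}=\sum_{H|\beta|<1/2}\frac1{\beta!}M_\beta(A_J)\,\partial^\beta\Psi_1(Z_J)+O(\mu\lambda^{-1/2}).
\]
Condition on the $\sigma$-field $\KK$ of Lemma \ref{center}. Since $B_0=0$, both $Z_J$ and $\GG_{J^r}$ are $\KK$-measurable. The moment $M_0$ is even with mean zero, so its term contributes $\lesssim\mu r^{2H-2}\le\mu r^{-1/2}$. Every other term contributes $\lesssim\mu r^{H-1}\lambda^{-H}\le\mu/\lambda$. This proves \eqref{low}.

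Part (ii) follows from Lemma \ref{mix}, using \eqref{low} for $r\le\sigma^2$ and \eqref{high} with $K=2$ for $r>\sigma^2$.
\end{proof}

Fix an even real function $\chi$ such that $\hat\chi$ is smooth, equal to $1$ on $\{|\xi|\le1\}$, and supported in $\{|\xi|\le2\}$. For $\sigma>\tau$ let $P_\sigma$ be the Fourier multiplier $\hat\chi(\sigma^H\xi)$. For $\sigma\le\tau$ let $P_\sigma$ be the identity. Put $Q_\sigma=P_{\sigma/2}-P_\sigma$. These operators are symmetric and uniformly bounded on $L^\infty$, and $Q_\sigma$ takes tests to bounded multiples of $\sigma$-tests. We also fix a dyadic constant $c_0$ with $c_0^H\le1/8$.

Let $0\le a<\ka+1/2$. A local field $\Phi$ has \emph{type $(a,M)$} if, for every grid interval $I$,
\begin{align}
\big\|\,|P_\sigma\Phi_I|_\infty\big\|_p&\lesssim M\sigma^{-a-\eta},\label{T1}\\
\|\ip{\Phi_I}{\Psi}\|_p&\lesssim M|I|^{1/2}(\sigma\wedge|I|)^{1/2+\ka-a-\eta}.\label{T2}
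\end{align}
Here $\sigma$ is any scale, $\sigma=\infty$ is also allowed in \eqref{T2}, and $\Psi$ is any $\sigma$-test for $I$.

\begin{lemma}\label{product}
Let $\Phi,\Phi'$ have types $(a,M),(a',M')$, where $a+a'<\ka+1/2$. For grid points $s<u<t$, the product $\Pi=\Phi_{[s,u]}\Phi'_{[u,t]}$ satisfies \eqref{T2} on $I=[s,t]$ with parameters $(a+a',MM')$. Moreover, if $\sigma\ge t-u$ is a scale and $|\xi|\le2\sigma^{-H}$, then
\begin{equation}\label{short}
\|\hat\Pi(\xi)\|_p\lesssim MM'\sigma^{1+\ka-a-a'-\eta}.
\end{equation}
\end{lemma}

\begin{proof}
We omit the intervals from the notation and put $\theta=1/2+\ka-a-a'>0$. For any scale $\lambda_0$,
\begin{equation}\label{tele}
\Phi\Phi'=P_{\lambda_0}\Phi\,P_{\lambda_0}\Phi'+\sum_{\tau<\lambda\le\lambda_0}\big(Q_\lambda\Phi\,P_{\lambda/2}\Phi'+P_\lambda\Phi\,Q_\lambda\Phi'\big).
\end{equation}
Let $\Psi$ be a $\sigma$-test for $I$. The function $Q_\lambda(\Psi P_{\lambda/2}\Phi')$ is $\GG_{[s,u]}$-measurable, and after division by $C|P_{\lambda/2}\Phi'|_\infty$ it is a $\lambda$-test for $[s,u]$. By \eqref{T1}, \eqref{T2} and H\"older's inequality,
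\[
\|\ip{Q_\lambda\Phi\,P_{\lambda/2}\Phi'}{\Psi}\|_p\lesssim MM'|I|^{1/2}\lambda^{\theta-\eta}.
\]
The same holds with the roles of the two intervals exchanged. So the sum in \eqref{tele} contributes $\lesssim MM'|I|^{1/2}\lambda_0^{\theta-\eta}$.

If $\sigma\le c_0|I|$, take $\lambda_0=\sigma/c_0$. The first term of \eqref{tele} then has spectrum disjoint from that of $\Psi$ and contributes nothing. Otherwise take $\lambda_0\asymp|I|$. The first term then contributes $\lesssim MM'|I|^{1/2+\theta-\eta}$, by the same argument with an $\infty$-test.

For \eqref{short}, write $\Phi'=P_\sigma\Phi'+\sum_{\tau<\lambda\le\sigma}Q_\lambda\Phi'$. In $\ip{\Phi\,Q_\lambda\Phi'}{e^{-i\xi\cdot x}}$ we may replace $\Phi$ by $P_{c_0\lambda}\Phi$: either this operator is the identity, or its multiplier equals $1$ on the relevant spectrum. Apply \eqref{T2} to $\Phi'$ and \eqref{T1} to $\Phi$. This bounds the term by $MM'\sigma^{1/2}\lambda^{\theta-\eta}$. The term $P_\sigma\Phi'$ is treated in the same way, and summing over $\lambda$ completes the proof.
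\end{proof}

The following proposition is the core of both theorems. It says that a field whose failure of additivity is under control is itself under control, up to a differential operator applied to $L$. Write
\[
\delta\Phi_{s,u,t}:=\Phi_{[s,t]}-\Phi_{[s,u]}-\Phi_{[u,t]} .
\]

\begin{proposition}\label{sew}
The field $L$ has type $(\ka,1)$. Next, let $\ka\le a<\ka+1/2$, and let $\Phi$ be a local field such that
\begin{itemize}
\item[(a)] $|\Phi_J|_\infty\lesssim M\tau^{-a-\eta}$ when $|J|=\tau$;
\item[(b)] $\delta\Phi_{s,u,t}$ is a sum of boundedly many products $\Phi'_{[s,u]}\Phi''_{[u,t]}$ of fields of types $(a',M')$ and $(a'',M'')$, with $a'+a''=a$ and $M'M''\le M$.
\end{itemize}
There is a unique operator $D=\sum_{H|\beta|\le a-\ka}d_\beta\partial^\beta$ such that
\begin{equation}\label{normal}
\E M_\beta\big((\Phi-DL)_{[0,1]}\big)=0\qquad\text{whenever }H|\beta|\le a-\ka .
\end{equation}
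It contains only even orders, $|d_\beta|\lesssim M\tau^{\ka-a+H|\beta|-\eta}$, and $\Phi-DL$ has type $(a,M)$.
\end{proposition}

\begin{proof}
\emph{Step 1: derivatives of $L$.} Let $|\beta|$ be even with $H|\beta|<1/2$, let $I$ be dyadic of length $\ell$, and let $\Psi$ be a $\sigma$-test for $I$. We claim that
\begin{equation}\label{Lest}
\|\ip{\partial^\beta L_I}{\Psi}\|_p\lesssim\ell^{1/2}(\sigma\wedge\ell)^{1/2-H|\beta|}.
\end{equation}
Write $\Psi=P_\ell\Psi+\sum_{\tau<\lambda\le\ell}Q_\lambda\Psi$. The first term contributes $\lesssim\ell^{1-H|\beta|}$. For $\lambda>2\tau$, move the derivatives onto $Q_\lambda\Psi$ and apply Lemma \ref{sums}(i) to $L$ with $h=\mu=\lambda$. For $\lambda=2\tau$, apply it to $\partial^\beta L$ with $h=\tau$ and $\mu=\tau^{1-H|\beta|}$. In both cases the contribution is $\lesssim\ell^{1/2}\lambda^{1/2-H|\beta|}$. The terms with $\lambda\ge\sigma/c_0$ vanish, and so does $P_\ell\Psi$ if $\ell\ge\sigma/c_0$. This proves \eqref{Lest}.

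\emph{Step 2: the operator $D$.} For a dyadic $J$ longer than $\tau$, with halves $J'$ and $J''$, let $A_J=\Phi_J-\Phi_{J'}-\Phi_{J''}$. For $|J|=\tau$ let $A_J=\Phi_J$. If $I$ is dyadic, then $\Phi_I$ is the sum of $A_J$ over all dyadic $J\subset I$ with $|J|\ge\tau$. Each $A_J$ satisfies \eqref{T2}. For $|J|>\tau$ this is Lemma \ref{product}. For $|J|=\tau$ it follows from (a), since the volume of the support is $\lesssim\tau^{1+\ka}$ in $L^p$. Lemma \ref{sums} now gives, for $|J|=h$,
\[
|\E M_\beta(A_J)|\lesssim Mh^{1+\ka-a+H|\beta|-\eta}.
\]

By integration by parts, the matrix $\E M_{\beta'}(\partial^\beta L_J)$ is triangular. Its entries vanish unless $\beta\le\beta'$, they are $O(h^{1+H|\beta'|-H|\beta|})$, and the diagonal entries are $\pm\beta!\,h$. Hence there is a unique operator $T_h=\sum_{H|\beta|<1/2}t_{h,\beta}\partial^\beta$ making
\[
\bar A_J:=A_J-T_hL_J
\]
neutral. It is the same for all $J$ of length $h$ by stationarity of increments, and it has only even orders by parity. Furthermore
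\begin{equation}\label{coef}
|t_{h,\beta}|\lesssim Mh^{\ka-a+H|\beta|-\eta}.
\end{equation}
By \eqref{Lest}, $\bar A_J$ satisfies the hypothesis of Lemma \ref{sums} with $\mu=Mh^{1+\ka-a-\eta}$.

Lemma \ref{center}(i) and the binomial theorem show that the mean moments of $\bar A_J$ of order less than $1/(2H)$ also vanish when taken about $Z_{[0,1]}$. So $(\Phi-\sum_hT_hL)_{[0,1]}$ is neutral. By triangularity, the unique solution $D$ of \eqref{normal} is the part of $\sum_hT_h$ with $H|\beta|\le a-\ka$. The bound on $d_\beta$ follows from \eqref{coef}.

For a scale $\lambda$, the coefficient of $\partial^\beta$ in $\sum_{h\le\lambda}T_h-D$ equals $-\sum_{h>\lambda}t_{h,\beta}$ if $H|\beta|\le a-\ka$, and $\sum_{h\le\lambda}t_{h,\beta}$ otherwise. In both cases it is
\begin{equation}\label{running}
O\big(M\lambda^{\ka-a+H|\beta|-\eta}\big).
\end{equation}

\emph{Step 3: the bound \eqref{T2}.} Let $I$ be dyadic of length $\ell$ and let $\Psi$ be a $\sigma$-test for $I$. Put $\lambda=\sigma\wedge\ell$ and $\theta=1/2+\ka-a\in(0,1/2]$. With inner sums over the dyadic $J\subset I$ of length $h$,
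\[
(\Phi-DL)_I=\sum_{\lambda<h\le\ell}\sum_JA_J+\sum_{h\le\lambda}\sum_J\bar A_J+\Big(\sum_{h\le\lambda}T_h-D\Big)L_I .
\]
Pair this identity with $\Psi$. By Lemma \ref{sums}(i), each $h$ in the first sum contributes $\lesssim M\ell^{1/2}\lambda^{\theta-\eta}$, and there are $O(\log(2/\lambda))$ such $h$. By Lemma \ref{sums}(ii), each $h$ in the second sum contributes $\lesssim M\ell^{1/2}h^{\theta-\eta}$, and these bounds sum geometrically. The last term contributes $\lesssim M\ell^{1/2}\lambda^{\theta-\eta}$ by \eqref{Lest} and \eqref{running}. This proves \eqref{T2} for dyadic $I$.

A general grid interval can be cut into two parts, each a union of dyadic intervals whose lengths are strictly monotone. Removing the longest one repeatedly, we write $(\Phi-DL)_I$ as a sum of dyadic terms and terms $\delta\Phi$, with boundedly many at each scale. Their bounds sum geometrically because of the factor $|I|^{1/2}$ in \eqref{T2}.

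\emph{Step 4: the bound \eqref{T1}.} Cut $I=[s,t]$ at the points of $\sigma\mathbb Z$ into pieces $J=[u,u']$. Then $(\Phi-DL)_I=\sum_JF_J$, where
\[
F_J=(\Phi-DL)_J+\delta\Phi_{s,u,u'},
\]
and the last term is omitted if $u=s$. By (b), $F_J$ is supported within $\tau^H$ of $B(J)$. We have
\begin{equation}\label{piece}
\big\|\,|P_\sigma F_J|_\infty\big\|_p\lesssim M\sigma^{-a-\eta}.
\end{equation}
For $\sigma=\tau$ this follows from (a), (b), \eqref{Lsup} and the bound on $d_\beta$. For $\sigma>\tau$, Step 3 and \eqref{short} give $\|\hat F_J(\xi)\|_p\lesssim M\sigma^{1+\ka-a-\eta}$ on the ball $|\xi|\le2\sigma^{-H}$. This ball has volume $C\sigma^{-1-\ka}$, so Fourier inversion gives \eqref{piece}. Since $p$ is arbitrary, \eqref{piece} also holds for the maximum over $J$.

If $\sigma>\tau$, split the kernel of $P_\sigma$ smoothly into a part supported in the ball of radius $\sigma^{H-\eta}$ and a remainder $g$. The rapid decay of $\chi$ and its derivatives gives $\int|\hat g|\lesssim\sigma^2$. If $\sigma=\tau$, put $g=0$. Then
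\[
|P_\sigma(\Phi-DL)_I|_\infty\le\NN_\sigma\max_J|P_\sigma F_J|_\infty+\sum_J|g*F_J|_\infty .
\]
Step 3 and Lemma \ref{product} give $\|\hat F_J(\xi)\|_p\lesssim M$ for all $\xi$, so the last sum is $\lesssim M\sigma$ in $L^p$. Now \eqref{overlap} gives \eqref{T1}.

Finally, $L$ is additive and satisfies \eqref{Lest}, so it satisfies \eqref{T2} with parameters $(\ka,1)$. Step 4 applies with $F_J=L_J$ and gives \eqref{T1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}(i)]
Choose $\tau$ with $\tau^H/2\le\eps\le\tau^H$. The series in \eqref{defG} is multiplicative over adjacent intervals, so
\begin{equation}\label{chen}
(\delta\Gamma_j)_{s,u,t}=\sum_{0<i<j}\Gamma_{i,[s,u]}\Gamma_{j-i,[u,t]} .
\end{equation}
We choose $D_j$ inductively so that $\Gamma_j$ has type $(j\ka,1)$ and $|D_jL_J|_\infty\lesssim\tau^{-j\ka-\eta}$ for $|J|\le\tau$. Both properties hold for $j=1$. For $2\le j\le k$, the field $\Phi=\Gamma_j-D_jL$ is a polynomial in $D_1L,\dots,D_{j-1}L$. It satisfies (a) and (b) with $M=1$ and $a=j\ka$, and our assumption on $Hd$ says precisely that $k\ka<\ka+1/2$. We take $D_j=-D$, and Proposition \ref{sew} together with \eqref{Lsup} completes the induction. Thus $D_j$ is determined by
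\begin{equation}\label{normalG}
\E M_\beta(\Gamma_{j,[0,1]})=0\qquad\text{whenever }H|\beta|\le(j-1)\ka,
\end{equation}
a condition which does not involve $\tau$.

Let $\Gamma'_j$ be constructed in the same way from some $\eps'\in[\eps/2,\eps]$ and possibly another $f$. Choose $\nu>0$ so small that $(k-1)\ka+\nu<1/2$, and that no interval $((j-1)\ka,(j-1)\ka+\nu]$ with $j\le k$ contains a multiple of $H$. We claim that $\Gamma_j-\Gamma_j'$ has type $(j\ka+\nu,\tau^\nu)$ for $1\le j\le k$. Condition (a) is immediate. Condition (b) follows by induction from \eqref{chen} and
\[
\Gamma_i\Gamma_{j-i}-\Gamma_i'\Gamma'_{j-i}=(\Gamma_i-\Gamma_i')\Gamma_{j-i}+\Gamma_i'(\Gamma_{j-i}-\Gamma'_{j-i}).
\]
The operator $D$ of Proposition \ref{sew} is zero. For $j\ge2$ this is \eqref{normalG}, and for $j=1$ it holds because both fields have total mass $1$ on $[0,1]$. This proves the claim.

Taking $\Psi=1$ in \eqref{T2}, we find that the two versions of $\gamma_{j,\eps}(t)$ differ by $O(\tau^\nu)$ in $L^p$ at grid points. Moving $t$ to the preceding grid point changes $\Gamma_{j,[0,t]}$ by $O(\tau^{-j\ka-\eta})$ on a set of volume $O(\tau^{1+\ka})$, by \eqref{chen} and \eqref{T1}. So the same estimate holds for all $t$. Summing over successive halvings of $\eps$ proves the convergence and the independence of $f$.

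For dyadic rationals $s<t$ and small $\eps$, we combine \eqref{chen}, \eqref{T2} and \eqref{short} with $\xi=0$ to get
\[
\|\gamma_{k,\eps}(t)-\gamma_{k,\eps}(s)\|_p\lesssim(t-s)^{1-(k-1)\ka-\eta}.
\]
By uniform convergence this holds for $\gamma_k$ and all $s<t$, and Kolmogorov's criterion gives the H\"older continuity. Finally, \eqref{varlow} shows that $\gamma_j(1)-\sum_{i<j}\lambda_i\gamma_i(1)$ has positive variance for any constants $\lambda_i$ and $2\le j\le k$.
\end{proof}

To prove Theorem \ref{main2}, we show that every bounded multiplicative system of local fields is described by the $\gamma_k$. Fix $n$ as in the theorem, and choose $a$ with
\[
(n-1)\ka<a<\min(\ka+2H,\tfrac12),\qquad\text{and }a\le n\ka\text{ if }\ka>0 .
\]
Set $n^*=n$ if $\ka>0$, and $n^*=\infty$ if $\ka=0$.

\begin{proposition}\label{compare}
Let $\Theta_1,\dots,\Theta_K$ be local fields which satisfy the relations \eqref{chen}, with $|\Theta_{k,J}|_\infty\lesssim\tau^{-\eta}$ for $|J|=\tau$. Put $G_k=\E\int\Theta_{k,[0,1]}$, and let $G_{k,l}$ be the coefficient of $z^k$ in $(\sum_iG_iz^i)^l$. Then for $k\le K$ and grid points $t$,
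\[
\Big\|\int\Theta_{k,[0,t]}-\sum_{l\le k\wedge n^*}G_{k,l}\,\gamma_l(t)\Big\|_p\lesssim\tau^{a+\ka-\eta}.
\]
\end{proposition}

\begin{proof}
Say that a field has \emph{order $b$} if it has type $(b,\tau^{b-\eta})$ for every $\eta$. Since all scales are at least $\tau$, it then has every order in $[0,b]$. Take $\Gamma_l$ with mollification parameter $\tau^H$, and put
\[
\tilde\Theta_k=\sum_{l\le k\wedge n^*}G_{k,l}\Gamma_l,\qquad\Delta_k=\Theta_k-\tilde\Theta_k .
\]
We prove by induction that $|G_k|\lesssim\tau^{\ka-\eta}$ and that $\Delta_k$ has order $a$.

Suppose this is known for all $i<k$. Then $\tilde\Theta_i$ and $\Theta_i$ have order $\ka$. Also $|G_{k,l}|\lesssim\tau^{l\ka-\eta}$ for $l\ge2$, since these coefficients involve only $G_1,\dots,G_{k-1}$. By \eqref{chen},
\[
\delta\Delta_k=\sum_{0<i<k}\big(\Delta_i\Theta_{k-i}+\tilde\Theta_i\Delta_{k-i}\big)+\sum_{l,l'\le n^*<l+l'}G_{k,l+l'}\Gamma_l\Gamma_{l'},
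\]
where first factors are taken on $[s,u]$ and second factors on $[u,t]$. The last sum is empty if $\ka=0$. In every product the orders add up to at least $a+\ka$.

Apply Proposition \ref{sew} to $\Delta_k+G_kL$, with exponent $a$ and $M=\tau^{a-\eta}$. This field does not involve $G_k$, so (a) holds. As $a-\ka<2H$, the operator $D$ is a scalar, and \eqref{normal} shows that $D=G_k$. This completes the induction.

Now apply Proposition \ref{sew} to $\Delta_k$ with exponent $a+\ka$. The mean mass of $\Delta_{k,[0,1]}$ is zero, so $D$ has no constant term and $\int DL_I=0$. Hence
\begin{equation}\label{mass}
\Big\|\int\Delta_{k,[0,t]}\Big\|_p\lesssim\tau^{a+\ka-\eta}.
\end{equation}

It remains to replace $\gamma_{l,\tau^H}$ by $\gamma_l$. Let $\Gamma'_l$ have mollification parameter $(\tau/2)^H$, and apply \eqref{mass} to the system $\tau^{l\ka}\Gamma_l'$, $l\le K\wedge n^*$. For this system $\sum G_iz^i=\tau^\ka z$, so
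\[
\|\gamma_{l,(\tau/2)^H}(t)-\gamma_{l,\tau^H}(t)\|_p\lesssim\tau^{a+\ka-l\ka-\eta}.
\]
The exponent is positive. Summing over $\tau,\tau/2,\dots$ and using $|G_{k,l}|\lesssim\tau^{l\ka-\eta}$ completes the proof.
\end{proof}

We need one crude estimate on the sausage. Let $w=w(\eps)$ be $\eps^{\ka/H}$ if $\ka>0$, and $1/\log(1/\eps)$ if $\ka=0$.

\begin{lemma}\label{crude}
For small $\eps$ we have $v(\eps)\gtrsim w$ and $\big\|\,|S_\eps([0,1])|\,\big\|_p\lesssim w^{c}$, where $c>0$ does not depend on $p$.
\end{lemma}

\begin{proof}
With mollification parameter $\eps$, the function $L_{[0,1]}$ has mass $1$ and is supported in $S_\eps([0,1])$. By Cauchy--Schwarz,
\[
\frac1{v(\eps)}\le\E\int L_{[0,1]}^2\lesssim\int_0^1(\eps^{1/H}+u)^{-Hd}du\lesssim\frac1w .
\]
If $\ka>0$, the upper bound follows with $c=1$ by cutting $[0,1]$ into intervals of length about $\eps^{1/H}$.

Let $\ka=0$, so that $H\le1/2$. We first bound the mean. Put $T_m=\exp(3^m)$, and let $Y_m$ count the integers $j\in[T_m,T_m^2]$ with $|B_j|\le1$. Then $\E Y_m\gtrsim3^m$, and $\E Y_m^2\lesssim9^m$ by (LND). So $\PP(Y_m\ge c3^m)\ge c$. By Lemma \ref{center}(iii), an event determined by $Y_m$ and an event determined by the earlier counts have covariance $O(T_{m-1}^{-H})$.

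Let $T$ be a large integer. The number of $m$ with $\sqrt{\log T}\le3^m\le\frac12\log T$ is of order $\log\log T$. Hence, with $\Lambda=c\sqrt{\log T}$,
\[
\PP\big(\#\{0<j\le T:|B_j|\le1\}<\Lambda\big)\lesssim(\log T)^{-c_1}
\]
for some $c_1\in(0,1/2)$. Call an integer $i\in[0,T)$ good if $|B_j-B_i|\le1$ for at least $\Lambda$ integers $j\in(i,i+T]$. A $3$-separated set of points $B_i$ with $i$ good has at most $2T/\Lambda$ elements. So all the points $B_0,\dots,B_{T-1}$ can be covered by balls of radius $3$ whose expected number is $\lesssim T(\log T)^{-c_1}$.

Increase the radii by $1+R$, where $R=(\log T)^{c_1/2d}$. The new balls cover $S_1([i,i+1])$ unless $B$ oscillates by more than $R$ on $[i,i+1]$. Such intervals contribute an expected volume $\lesssim Te^{-cR^2}$. Thus $\E|S_1([0,T])|\lesssim T(\log T)^{-c_1/2}$, and by scaling $v(\eps)\lesssim w^{c_1/2}$.

For higher moments, cut $[0,1]$ into dyadic intervals $J$ of length $h\asymp w$. The variables $X_J=|S_\eps(J)|-\E|S_\eps(J)|$ have $\|X_J\|_p\lesssim h$. By Lemma \ref{center}(ii), Lemma \ref{mix} applies with $e_m\lesssim hm^{-1/2}$. Therefore
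\[
\big\|\,|S_\eps([0,1])|\,\big\|_p\le v(\eps h^{-H})+\Big\|\sum_JX_J\Big\|_p\lesssim w^{c_1/2}+h^{1/2}\log(1/h).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Since $a+\ka>n\ka$, we can choose $A$ with $A(a+\ka)>n$ and $A\ka<1$. Take $\tau\asymp w^A$. Then $\eps':=\eps\tau^{-H}$ tends to zero, and $w(\eps')\asymp w^{1-A\ka}$.

Let $N_I(x)$ be the number of grid intervals $J\subset I$ of length $\tau$ with $x\in S_\eps(J)$, and put
\[
\Theta_{k,I}=\binom{N_I}{k}.
\]
By Vandermonde's identity, these local fields satisfy the hypotheses of Proposition \ref{compare}. We claim that
\begin{equation}\label{many}
\Big\|\int\Theta_{k,[0,1]}\Big\|_p\lesssim w^{ck},
\end{equation}
where $c>0$ may depend on $p$ but not on $k$.

If $N_{[0,1]}(x)\ge k$, then $x$ lies in the sausages of $q=\lceil k/2\rceil$ pairwise nonadjacent intervals $J_1,\dots,J_q$. Let $r_1,\dots,r_{q-1}$ be the lengths of the gaps between them. Condition on the increments within the $J_i$, and integrate over the increments across the gaps using (LND). This gives
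\[
\E\Big|\bigcap_iS_\eps(J_i)\Big|\lesssim\prod_ir_i^{-Hd}\ \E\prod_i|S_\eps(J_i)|\lesssim\prod_ir_i^{-Hd}\ \big(\tau^{Hd}w(\eps')^c\big)^q,
\]
by H\"older's inequality, scaling and Lemma \ref{crude}. Summing over the intervals, we find that the volume $V$ of $\{N_{[0,1]}\ge k\}$ satisfies $\E V\lesssim(w(\eps')^c\log(1/\tau))^q$. All moments of $V$ are bounded, so $\|V\|_{2p}\lesssim(\E V)^{1/4p}$. Since $\int\Theta_{k,[0,1]}\le\NN_\tau^kV$, the claim follows from \eqref{overlap}.

Fix $p$, and take $K>n$ with $cK>n$. For a grid point $t$, the Bonferroni inequalities give
\[
\Big|\,|S_\eps([0,t])|+\sum_{k\le K}(-1)^k\int\Theta_{k,[0,t]}\Big|\le\int\Theta_{K+1,[0,1]} .
\]
Taking expectations at $t=1$ shows that $\sum_{k\le K}(-1)^kG_k=-v+O(w^{cK})$. Raise this to the power $l\le K$. By \eqref{many}, each product $G_{k_1}\cdots G_{k_l}$ with $k_1+\dots+k_l>K$ is $O(w^{cK})$, so
\[
\sum_{k\le K}(-1)^kG_{k,l}=(-v)^l+O(w^{cK}).
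\]
Proposition \ref{compare} now gives, in $L^p$,
\[
|S_\eps([0,t])|=-\sum_{l\le K\wedge n^*}(-v)^l\gamma_l(t)+O\big(w^{cK}+\tau^{a+\ka-\eta}\big).
\]
The error is $o(w^n)$, and hence $o(v^n)$ by Lemma \ref{crude}. The terms with $l>n$ are $o(v^n)$ because $v\to0$.

Finally, moving an arbitrary $t$ to the grid changes the volume by $O(\tau^{1+\ka})$. Subadditivity gives $v\lesssim\tau^\ka$, so each $v^l\gamma_l(t)$ changes by $O(\tau^{1+\ka-\eta})$. Both errors are $o(v^n)$.
\end{proof}

\section*{Appendix: The expected volume of the sausage}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\begin{proof}[Proof of Proposition \ref{mean}(i)]
The function $T\mapsto\E|S_1([0,T])|$ is increasing and subadditive, so its ratio to $T$ has a finite limit. By scaling, $v(\eps)=\eps^d\,\E|S_1([0,\eps^{-1/H}])|$. The limit is positive by the lower bound in Lemma \ref{crude}, whose proof is valid for every $\ka>0$.
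\end{proof}

\begin{proof}[Proof of Proposition \ref{mean}(ii)]
Put $T=\eps^{-d}$, $c_*=(2\pi)^{-d/2}$ and $A_k(T)=\E\alpha_{k,\eps}(1)$. Scaling gives $\E\alpha_{k,\eps}(t)=tA_k(tT)$. We first show that
\begin{equation}\label{Q}
A_2(T)\sim c_*\log T,\qquad Q(T):=A_3(T)-A_2(T)^2=(c_*^2b_d+o(1))\log T .
\end{equation}
We have
\[
A_2=\int_0^\infty\Big(1-\frac rT\Big)_+k_2(r)\,dr,\qquad
A_3=\iint_{r,s>0}\Big(1-\frac{r+s}T\Big)_+k_3(r,s)\,dr\,ds,
\]
where $k_2(r)=\E(f*f)(B_r)$ and $k_3(r,s)=\E F(B_r,B_{r+s}-B_r)$. Here
\[
F(x,y)=\int f(z+x)f(z)f(z-y)\,dz
\]
is a compactly supported probability density whose two marginals are $f*f$. Time reversal shows that $k_3$ is symmetric. Also $k_2$ is bounded, and $k_2(s)=c_*s^{-1}(1+O(s^{-2H}))$. This gives the first part of \eqref{Q}.

The two increments in $k_3$ have correlation $\rho=\rho(r/s)$. It is bounded away from $\pm1$, and $|\rho|\lesssim(r/s)^H$ for $r\le s$. Let $s\ge\max(r,1)$. Given $B_r=x$, the density of the second increment on bounded sets is
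\[
c_*s^{-1}\Big(1+O\big(s^{-2H}+\rho^2(1+|x|^2r^{-2H})\big)\Big).
\]
It follows that
\[
|k_3(r,s)-k_2(r)k_2(s)|\lesssim\frac1{(1+r)s}\Big(\frac{1+r}{s}\Big)^{2H}.
\]
If $r,s\to\infty$ with a fixed ratio, then $rs\,k_3(r,s)\to c_*^2(1-\rho^2)^{-d/2}$. Dominated convergence and the symmetry $\rho(u)=\rho(1/u)$ now give
\[
s\int_0^s\big(k_3(r,s)-k_2(r)k_2(s)\big)dr\longrightarrow\tfrac12c_*^2b_d,
\]
and the corresponding integral of the absolute value stays bounded. So replacing $k_3(r,s)$ by $k_2(r)k_2(s)$ decreases $A_3$ by $(c_*^2b_d+o(1))\log T$. What remains is $A_2^2+O(1)$, because on $[0,T]^2$ the weights $(1-\frac{r+s}T)_+$ and $(1-\frac rT)(1-\frac sT)$ differ by at most $rs/T^2$. This proves \eqref{Q}.

Let $e_k(t)=\E\gamma_k(t)/t$ for $0<t\le1$. By Theorem \ref{main1} and \eqref{invert},
\[
e_2(t)=\lim_{T\to\infty}\big(A_2(tT)-A_2(T)\big),\qquad
e_3(t)-e_2(t)^2=\lim_{T\to\infty}\big(Q(tT)-Q(T)\big).
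\]
Taking Ces\`aro means along $T=t^{-j}$ and using \eqref{Q}, we obtain
\[
e_2(t)=c_*\log t,\qquad e_3(t)-e_2(t)^2=c_*^2b_d\log t .
\]

By scaling, $v(t^{-H}\eps)=\E|S_\eps([0,t])|/t$. Theorem \ref{main2} with $n=4$ therefore gives
\[
v(t^{-H}\eps)=v-e_2(t)v^2+e_3(t)v^3+O(v^4),\qquad v=v(\eps),
\]
uniformly for $t\in[1/e,1]$. Put $y(s)=1/v(e^{-Hs})$, which tends to infinity by Lemma \ref{crude}. Taking reciprocals, we get, uniformly for $\theta\in[0,1]$,
\[
y(s)-y(s-\theta)=\theta\Big(c_*-\frac{c_*^2b_d}{y(s)}\Big)+O\big(y(s)^{-2}\big).
\]
Summation gives first $y(s)\sim c_*s$, and then $y(s)=c_*s+O(\log s)$. Hence the function $y(s)-c_*s+c_*b_d\log s$ has oscillation $O(s^{-2}\log s)$ on $[s-1,s]$, and so it converges. Setting $s=d\log(1/\eps)$ completes the proof.
\end{proof}

\end{document}
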